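\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{theom}[dfn]{Theorem}
\newtheorem{rem}[dfn]{Remark}
\newtheorem{ex}[dfn]{Example}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\DeclareMathOperator{\sch}{sch}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\II}{\mathbb{I}}
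\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\vac}{\mathbf{1}}

\title[Mock modular invariance of characters]
{Mock modular invariance of characters of relatively cofinite vertex operator superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a mock modular counterpart of Zhu's theorem. Let $V$ be a vertex operator superalgebra whose $C_2$-algebra is finite over the polynomial ring in one current. We show that the generic simple modules form finitely many one-parameter families, whose supercharacters are Gaussians multiplied by Jacobi forms. If the Gaussians have negative index, every other supercharacter is a combination of these or a mixed mock Jacobi form built from Appell--Lerch sums. Its $S$-transform is a finite sum of supercharacters, with polynomial coefficients, plus an integral over the families. No character formula and no semisimplicity assumption is used.
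\end{abstract}

\maketitle

\section{Introduction}

Zhu's theorem \cite{Zhu} deduces the modular invariance of characters from intrinsic properties of a vertex operator algebra. Its essential hypothesis is $C_2$-cofiniteness. Miyamoto \cite{Mi} removed the rationality assumption at the cost of polynomial coefficients, and there are versions for superalgebras \cite{DZ} and for Jacobi forms \cite{KM,HvE}.

Many vertex operator superalgebras (VOSAs) are not $C_2$-cofinite and have characters which are only mock modular \cite{KW1,STT,AC,KW2}. For the non-unitary $\mathcal{N}=2$ minimal models, Sato \cite{Sa} showed that the $S$-transform of an atypical character is a finite sum of atypical characters plus an integral of typical ones. All of these results start from explicit character formulas.

In this paper we show that this behaviour is forced by a finiteness condition. Let $V$ be a VOSA of CFT type with a current $J$ which has integral charges and rational level $\kappa$. We call $V$ \emph{relatively cofinite} if
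\begin{equation}\label{cof}
\dim V/\bigl(C_2(V)+J_{(-1)}V\bigr)<\infty .
\end{equation}
We work in the Ramond sector, and put
$$\sch L=\str_Lq^{L_0-c/24}z^{J_0},\qquad e^m_\lambda=q^{\lambda^2/4m}z^\lambda\qquad(q=e^{2\pi i\tau},\ z=e^{2\pi iu}).$$
By a \emph{Jacobi form} we mean a component of a vector-valued Jacobi form for some finite-dimensional representation, with no condition at the cusp.

\begin{thmA}
Let $V$ be relatively cofinite. The supercharacters of simple modules are holomorphic on $\HH\times\C$. There are finitely many $m_i\in\Q^\times$ and Jacobi forms $f_i$, of weight $-\frac12$ and index $\frac\kappa2-m_i$, such that all but countably many simple modules have a supercharacter of the form $f_ie^{m_i}_\lambda$ with $\lambda\in\C$. Every modular transform of $f_i$ is a $\C[\tau]$-linear combination of the $f_j$ with $m_j=m_i$.
\end{thmA}

We call the functions $f_ie^{m_i}_\lambda$ \emph{typical characters}. We say that $V$ is of \emph{negative type} if all $m_i$ are negative. This is automatic when $\kappa\le0$, and it holds for all $\mathcal N=2$ minimal models.

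\begin{thmB}
Let $V$ be relatively cofinite and of negative type. Modulo typical characters, the supercharacters of simple modules span a finite-dimensional space. If the charges of a simple module $L$ are not rational, then $\sch L$ is a linear combination of typical characters. If they are rational, the following hold.
\begin{enumerate}
\item For small $\epsilon>0$ we have
$$e^{-\frac{\pi i\kappa u^2}{\tau}}\sch L\Bigl(-\frac1\tau,\frac u\tau\Bigr)
=\sum_{L'}P_{L'}(\tau,u)\sch L'+\sum_i\int_{\epsilon+i\R}K_i(\tau,\xi)\,f_ie^{m_i}_\xi\,d\xi .$$
The first sum runs over finitely many simple modules, and the $P_{L'}$ are polynomials. The kernels $K_i$ are polynomial in $\tau$ and rational in $e^{2\pi i\xi/n}$ for some positive integer $n$.
\item We have $\sch L=\phi+\sum_\nu c_\nu f_{i_\nu}B_\nu$, a finite sum. Here $\phi$ is a meromorphic Jacobi form of weight $0$ and index $\frac\kappa2$, the $c_\nu$ are constants, and each $B_\nu$ is a combination of $u$-derivatives of an Appell--Lerch sum. Replacing these sums by Zwegers' completions turns $\sch L$ into a real-analytic Jacobi form.
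\end{enumerate}
\end{thmB}

The proof studies the differential equations satisfied by torus one-point functions. Their solution space is infinite-dimensional in general. We show that, up to finite codimension, it is governed by heat equations. The Appell--Lerch sums then appear as solutions of a difference equation for the spectral flow.

We close with some remarks on earlier work.
\begin{itemize}
\item Arakawa, van Ekeren and Li \cite{AvEL} extend Zhu's theorem to stably quasi-lisse, stably rational vertex algebras. Their differential equations are holonomic, so neither a continuous spectrum nor mock modularity occurs. We use the same kind of charged blocks, which go back to \cite{Zhu,MTZ,HvE}.
\item Integral transformation laws over standard modules were proposed by Creutzig and Ridout \cite{CR}. Creutzig \cite{Cr} derives the associated Verlinde formula from a suitable conformal embedding. We assume no such realization.
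\item Lemma \ref{growth} is a relative version of the spanning sets of \cite{GN,Bu}. Theorem \ref{complete} plays the role of Miyamoto's pseudo-trace theorem, and its proof uses the idea behind Li's regular representations \cite{Li2}. The facts about Appell--Lerch sums are taken from Zwegers \cite{Zw}.
\item Theorem B determines the form of the transformation law, but not its coefficients, which are computed in the $\mathcal N=2$ case in \cite{Sa}. Polynomial coefficients cannot be avoided in general, even for $C_2$-cofinite $V$ \cite{Mi}. We do not treat atypical characters when some $m_i$ is positive, nor cofiniteness relative to several currents.
\end{itemize}

\section{Preliminaries}

\subsection{Notation}
Put $D_\tau=q\partial_q$ and $D_u=z\partial_z$. In weight $k\in\frac12\Z$ and index $m\in\Q$ we define operators on functions $F(\tau,u)$ by
\begin{align*}
\st F&=F(\tau,u+1),& \sigma^rF&=q^{mr^2}z^{2mr}F(\tau,u+r\tau),\\
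\sT F&=F(\tau+1,u),& \sS F&=(-i\tau)^{-k}e^{-2\pi imu^2/\tau}F(-1/\tau,u/\tau).
\end{align*}
Up to scalars, $\st,\sigma,\sT,\sS$ give an action of the Jacobi group $SL_2(\Z)\ltimes\Z^2$, and $\sS\sigma=\st^{-1}\sS$. Weights and indices add in products. The letter $N$ denotes a sufficiently divisible positive integer. Then $\st^N$ and $\sigma^N$ generate a normal subgroup $\Gamma_N\cong\Z^2$, on which $\sS$ and $\sT$ act as generators of $SL_2(\Z)$.

A function is \emph{finite} under an operator or a group if its images span a finite-dimensional space. Thus a Jacobi form is a function which is finite under the Jacobi group.

Let $\Delta_m=D_\tau-D_u^2/4m$, and let $\cH_m$ be its kernel in the holomorphic functions on $\HH\times\C$. We give $\cH_m$ weight $\frac12$ and index $m$. The Jacobi group then preserves $\cH_m$ and the left ideal generated by $\Delta_m$. We have $\sigma^re^m_\lambda=e^m_{\lambda+2mr}$ and
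\begin{equation}\label{gauss}
\sS e^m_\lambda=\frac1{\sqrt{2m}}\int e^{-\pi i\lambda\xi/m}e^m_\xi\,d\xi .
\end{equation}
For $m>0$ the contour is $\R$. For $m<0$ it is $\epsilon+i\R$, oriented upwards, and $\sqrt{2m}=i\sqrt{2|m|}$.

Put $\Lambda_+=\C[z^{\pm1}][[q]]$ and $\Lambda=\Lambda_+[q^{-1}]$. Let $\cD_+=\Lambda_+[D_u,D_\tau]$ and $\cD=\Lambda[D_u,D_\tau]$ be the corresponding Noetherian rings of differential operators. For $h,j\in\C$ let $\FF_{h,j}$ be the $\cD$-module of formal series
$$\sum_{n\ge n_0}\sum_{d\in\Z}c_{n,d}(\tau,u)\,q^{h+n}z^{j+d},\qquad c_{n,d}\in\C[\tau,u].$$
A series is \emph{regular} if it lies in $\C[\tau,u]\otimes q^hz^j\Lambda$.

A holomorphic function on $\HH\times\C$ is \emph{moderate} if, for every $s>0$, it is bounded by some $e^{C\im\tau}$ on the region
$$\im\tau\ge1,\qquad|\re\tau|\le s,\qquad|\re u|\le s,\qquad|\im u|\le s\im\tau .$$

\begin{lem}\label{expand}
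A moderate function which is $\st$-finite and $\sT$-finite is a finite sum of convergent regular series.
\end{lem}

\begin{proof}
The Jordan decomposition of $\st$ and $\sT$ writes it as a finite sum of terms $\tau^au^bq^hz^jF$, with $F$ moderate and periodic in both variables. Estimating along $\im u=\pm\im\tau$ shows that the coefficient of $q^nz^d$ in $F$ vanishes unless $n\ge|d|-C$.
\end{proof}

\subsection{Modules and their characters}
Throughout, $V=\bigoplus_{n\in\frac12\Z_{\ge0}}V_n$ is a VOSA with conformal vector $\omega$, with $\dim V_n<\infty$ and $V_0=\C\vac$. The vector $J\in V_1$ is even and primary, $J_{(1)}J=\kappa\vac$ with $\kappa\in\Q$, and $J_{(0)}$ is diagonalizable with integer eigenvalues, called \emph{charges}. We assume \eqref{cof}. Equivalently, $R_V=V/C_2(V)$ is a finitely generated $\C[J]$-module.

We use the cylinder coordinate $x$, with $w=e^x$. By Zhu's change of variables \cite[\S4.2]{Zhu}, a weak $e^{2\pi iL_0}$-twisted (Ramond) module is a superspace with fields $a(x)=\sum_{k\in\Z}a_kw^{-k}$ such that $a_kv=0$ for $k\gg0$, $\vac(x)=1$, and the following holds for $l\gg0$. The series $(w_1-w_2)^la(x_1)b(x_2)$ equals $\pm(w_1-w_2)^lb(x_2)a(x_1)$, and it becomes $(w_1-w_2)^l(Y(a,x)b)(x_2)$ when $x_1=x_2+x$.

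In this picture $\omega_0=L_0-c/24$. A \emph{weight} $(h,j)$ is a generalized eigenvalue of $(\omega_0,J_0)$, and $a_k$ shifts weights by $(-k,d)$ if $a$ has charge $d$. A \emph{module} is a weak module as above which is the sum of its weight spaces, with $\re h$ bounded below. On a simple module $\omega_0$ and $J_0$ are diagonalizable. Its \emph{highest weight} is the weight with minimal $h$ and, subject to this, maximal $j$.

The spectral flow $\sigma M$ of $M$ has the fields $w^d(e^{J_{(1)}}a)(x)$; see \cite{Li1}. It moves the weight $(h,j)$ to $(h+j+\frac\kappa2,\,j+\kappa)$. So $\sch\sigma M=\sigma\sch M$, where supercharacters have weight $0$ and index $\frac\kappa2$.

\begin{lem}\label{growth}
Let $M=\bigoplus_{n\ge n_0,\,d\in\Z}M_{n,d}$ be a weak module generated by $v\in M_{0,0}$, graded so that $a_k$ has degree $(-k,\text{charge of }a)$.
\begin{enumerate}
\item Each $M_{n,d}$ is a finitely generated $\C[J_0]$-module.
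\item Suppose that $v$ is an eigenvector of $J_0$. For every $s\in\Z_{>0}$ there is $C$ such that
$$\sum_{n,d}\dim M_{n,d}\;e^{-y(n-s|d|)}\le e^{C(y+1/y)}\qquad(y>0).$$
\end{enumerate}
The same holds over any extension field of $\C$.
\end{lem}

\begin{proof}
Filter $M$ by giving $b^1_{k_1}\cdots b^l_{k_l}v$ the sum of the conformal weights of the $b^i$. Both $[a_k,b_l]$ and the difference $(a_{(-1)}b)(x)-{:}a(x)b(x){:}$ are expressed through the modes of the $a_{(n)}b$ with $n\ge0$, which have smaller weight. Also $(L_{-1}a)_k=-ka_k$. Hence $\gr M$ is a cyclic module over a supercommutative algebra $\Xi$ of operators, and $a\mapsto a(x)$ is an algebra homomorphism $R_V\to\Xi((w))$. So $\Xi$ is generated by the modes of homogeneous generators $a^1=J,a^2,\dots,a^r$ of $R_V$, of charges $d_i$.

The modes $a^i_k$ with $k>0$ are nilpotent, and they vanish for $k\gg0$. Modulo the nilradical, the fields are therefore power series in $w$, and $a\mapsto a_0$ is a homomorphism. As $a^i$ is integral over $\C[J]$, the mode $a^i_0$ is integral over $\C[J_0]$. This proves (1).

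In (2) we have $J_0=0$ in $\Xi$, so every $a^i_0$ is nilpotent. Since $R_V$ has only finitely many charges, $a^i$ is nilpotent if $d_i\ne0$, and then so are all its modes. Give $a^i_k$ the degree $-k-s|d_i|$. Only finitely many non-zero modes have degree $\le0$, and they are nilpotent. Each positive integer is the degree of at most $r$ modes. So the sum is at most $Ce^{Cy}\prod_{n\ge1}(1-e^{-ny})^{-r}$.
\end{proof}

\begin{cor}\label{moderate}
Let $M$ be a module generated by a joint eigenvector of $\omega_0$ and $J_0$. Then each $\sigma^nM$ is a module, $\sch M$ is holomorphic on $\HH\times\C$, and all its Jacobi transforms are moderate.
\end{cor}

\begin{proof}
Only the last claim needs comment. Put $\tau'=\frac{a\tau+b}{c\tau+d}$ and $u'=\frac u{c\tau+d}$ with $c\neq0$. On the region defining moderate growth, $\tau'$ and $u'$ are bounded, $\im\tau'\asymp1/\im\tau$, $\im u'=O(\im\tau')$ and $uu'=O(\im\tau)$. Now apply Lemma \ref{growth} (2) with $y=2\pi\im\tau'$.
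\end{proof}

\subsection{Classification of simple modules}
The following is proved in Appendix \ref{appA}.

\begin{theom}\label{families}
There are finitely many triples $(m_i,\alpha_i,\beta_i)\in\Q^\times\times\Q\times\C$ and convergent series $f_i^\circ\in\Z[z^{\pm1}][[q]]$ with the following properties. Put $f_i=q^{\beta_i}z^{-\alpha_i}f_i^\circ$.
\begin{enumerate}
\item For each $i$ and $\lambda\in\C$ there is a non-empty finite set of \emph{standard modules}, generated by a vector of highest weight $(\lambda^2/4m_i+\beta_i,\ \lambda-\alpha_i)$, with supercharacter $f_ie^{m_i}_\lambda$.
\item All but finitely many simple modules are quotients of a standard module with the same highest weight space. All but countably many are standard.
\item In index $\frac\kappa2-m_i$ the function $f_i$ is $\Gamma_N$-invariant, and $m_i\le\frac\kappa2$.
\item If $\prod_l(\omega-J^2/4n_l)$ is nilpotent in $R_V$, then each $m_i$ is one of the $n_l$.
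\end{enumerate}
\end{theom}

Let $\cT$ be the span of the typical characters. Sums over $i$ will run over a subset of the indices chosen so that, for each $m$, the $f_i$ with $m_i=m$ form a basis of their span. Being series in $q$ and $z$, they are then linearly independent over $\C[\tau,u]$.

\begin{cor}\label{triang}
Let $V$ be of negative type. Only finitely many simple modules have highest weight in a given set $(h+\Z_{\ge0})\times(j+\Z)$. The supercharacters of simple modules span a finite-dimensional space modulo $\cT$.
\end{cor}

\begin{proof}
The first claim holds because $\re\bigl((j+d)^2/4m_i\bigr)\to-\infty$ as $d\to\pm\infty$. Let $L$ be a simple module other than the finitely many exceptions in Theorem \ref{families} (2). Then $\sch L$ is a typical character minus supercharacters of simple modules whose highest weights come strictly later in the order defining the highest weight. By the first claim, iterating this terminates.
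\end{proof}

\begin{rem}\label{generic}
The polynomial $\lambda^2/4m-(\lambda+\delta)^2/4m'$ is non-constant unless $m=m'$ and $\delta=0$. So it avoids a given class modulo $\Z$ for all $\lambda$ outside a countable set. Together with Theorem \ref{families} this has two consequences.
\begin{enumerate}
\item Fix $m,\alpha,\beta$. For $\lambda$ outside a countable set, only finitely many simple modules have weights in $(\lambda^2/4m+\beta,\lambda-\alpha)+\Z^2$. Their supercharacters are of the form $f_ie^m_\lambda$ with $m_i=m$.
\item For $j$ outside a countable set and any $h$, the simple modules with weights in $(h,j)+\Z^2$ are standard, and the standard modules with such weights all have the same pair $(m_i,\lambda)$. We call such $j$ \emph{generic}.
\end{enumerate}
\end{rem}

\subsection{Torus blocks}
For $d\in\Z$ put
$$E_d(x)=\sum_{k\neq0}\frac{w^{-k}}{1-q^kz^{-d}}
=\frac1{w-1}+\sum_{k>0}\Bigl(\frac{w^{-k}q^kz^{-d}}{1-q^kz^{-d}}-\frac{w^kq^kz^d}{1-q^kz^d}\Bigr).$$
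Its expansion at $x=0$ lies in $x^{-1}+\Lambda_+[[x]]$.

\begin{dfn}
A \emph{block} with values in a $\cD$-module $X$ is a linear map $Z\colon V\to X$ such that, for $a$ of charge $d$ and any $b$,
\begin{equation}\label{B1}
Z(Y(a,x)b)=C(a,b)+\sum_{n\ge0}Z(a_{(n)}b)\frac{(-\partial_x)^n}{n!}E_d(x)
\end{equation}
with $C(a,b)\in X$ independent of $x$, and
\begin{equation}\label{B2}
(1-z^{-d})C(a,b)=Z(a_{(0)}b),\quad C(J,b)=D_uZ(b),\quad C(\omega,b)=D_\tau Z(b).
\end{equation}
Let $V\to\cM$ be the universal block, and let $I\subset\cD$ be the annihilator of the image of $\vac$.
\end{dfn}

For a simple or standard module, $Z(b)=\str b_0q^{\omega_0}z^{J_0}$ is a formal block. This is Zhu's recursion: cyclicity of the supertrace gives
$$(1-q^kz^{-d})\str a_kb_{-k}q^{\omega_0}z^{J_0}=\sum_{n\geq0}\frac{k^n}{n!}Z(a_{(n)}b).$$
Hence $I$ kills the supercharacters of these modules.

We call a $\cD$-module $X$ \emph{finite} if $X=\Lambda X_+$ for a $\cD_+$-submodule $X_+$ which is finitely generated over $\Lambda_+[D_u]$. Submodules and quotients of finite modules are finite.

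\begin{lem}\label{Mfinite}
The module $\cM$ is finite.
\end{lem}

\begin{proof}
The coefficient of $x$ in \eqref{B1} writes $Z(a_{(-2)}b)$ as a $\Lambda_+$-combination of values of $Z$ in lower weight. The constant term for $a=J$ does the same for $Z(J_{(-1)}b)-D_uZ(b)$. By \eqref{cof} and induction on the weight, $\Lambda_+[D_u]Z(V)$ is finitely generated. The constant term for $a=\omega$ shows that it is stable under $D_\tau$.
\end{proof}

Let $\MM$ be the field of meromorphic functions on $\HH\times\C$, and put $\DD=\MM[D_u,D_\tau]$. The same relations define blocks over $\DD$ and a left ideal $\II\subset\DD$. To compare $I$ with $\II$, let $\KK$ be the field of fractions of the ring of series in $\Lambda$ which converge on $\HH\times\C$. It is a subfield of both $\MM$ and $\operatorname{Frac}\Lambda$, and it contains the coefficients of $E_d$ and the $f_i^\circ$. So all the modules that we compare are defined over $\KK$. Kernels, ranks and torsion commute with extension of the coefficient field, and regular series form a torsion-free $\Lambda$-module. In particular, \emph{a convergent regular series is killed by $I$ if and only if its sum is killed by $\II$.}

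By Lemma \ref{Mfinite}, $\DD/\II$ is finitely generated over the principal ideal domain $\MM[D_u]$. Let $\II_c/\II$ be its torsion submodule. This is the largest $\DD$-submodule of finite dimension over $\MM$. Let $\cS\supset\cS_c$ be the spaces of holomorphic functions on $\HH\times\C$ killed by $\II$ and by $\II_c$. The next two statements are proved in Appendix \ref{appB}.

\begin{prp}\label{jacobi}
In weight $0$ and index $\frac\kappa2$, the Jacobi group preserves $\II$, $\cS$ and $\cS_c$. The quotient $\cS/\cS_c$ is finite-dimensional.
\end{prp}

\begin{theom}\label{complete}
Every series in $\FF_{h,j}$ killed by $I$ has the form $\sum_LP_L(\tau,u)\sch L$. Here the $P_L$ are polynomials, and $L$ runs over the simple modules with highest weight in $(h_0+\Z_{\ge0})\times(j+\Z)$, for some $h_0\in h+\Z$.
\end{theom}

\section{Typical modular transformation law}

In this section $V$ need not be of negative type. For $m\in\Q^\times$ let $W_m$ be the space of holomorphic functions $g$ such that $ge^m_\lambda\in\cS$ for all $\lambda$. It contains the $f_i$ with $m_i=m$.

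\begin{lem}\label{Wm}
The space $W_m$ is finite-dimensional, and it is Jacobi invariant in weight $-\frac12$ and index $\frac\kappa2-m$. Moreover $W_m\cH_m\subset\cS_c$.
\end{lem}

\begin{proof}
We have $\DD=\MM[D_u]\oplus\DD\Delta_m$, and a non-zero element of $\MM[D_u]$ cannot kill all $e^m_\lambda$. So $g\in W_m$ if and only if $\II\circ g\subset\DD\Delta_m$. This condition is Jacobi invariant. Since $\DD/\DD\Delta_m$ is torsion-free over $\MM[D_u]$, it implies $\II_c\circ g\subset\DD\Delta_m$. Hence $W_m\cH_m\subset\cS_c$.

By Lemma \ref{Mfinite}, $\II$ contains an operator $P$ which is monic in $D_\tau$ over $\MM[D_u]$. Write $P=\sum b_{kl}D_u^k\Delta_m^l$. Every $g\in W_m$ satisfies
$$\sum b_{kl}(D_u+\lambda)^k\Bigl(\Delta_m-\frac{\lambda D_u}{2m}\Bigr)^lg=0$$
identically in $\lambda$. The top coefficient in $\lambda$ is a non-zero element of $\MM[D_u]$ which kills $g$, and the constant coefficient gives $Pg=0$. These two equations have a finite-dimensional space of solutions.
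\end{proof}

\begin{theom}\label{typical}
Every Jacobi transform of $f_i$ lies in $\sum_{m_j=m_i}\C[\tau]f_j$. In particular, with $m=m_i$,
$$\sS(f_ie^m_\lambda)=\sum_{m_j=m}\frac{S_{ij}(\tau)}{\sqrt{2m}}\int e^{-\pi i\lambda\xi/m}f_je^m_\xi\,d\xi,\qquad S_{ij}\in\C[\tau].$$
\end{theom}

\begin{proof}
Let $g\in W_m$ be a Jacobi transform of $f_i$. It is moderate, by the estimate in Corollary \ref{moderate}, and it is $\st$- and $\sT$-finite by Lemma \ref{Wm}. So it is a finite sum of regular series $g_\nu$ whose exponents lie in distinct classes modulo $\Z^2$. Each $g_\nu e^m_\lambda$ is killed by $I$.

Choose $\lambda$ outside a countable set. Theorem \ref{complete} and Remark \ref{generic} (1) give $g=\sum_{m_j=m}P_j(\tau,u)f_j$. Since $g$ and the $f_j$ are invariant under $\st^N$, the polynomials $P_j$ do not depend on $u$. The formula now follows from \eqref{gauss}.
\end{proof}

Together with Corollary \ref{moderate}, Theorem \ref{families} and Lemma \ref{Wm}, this proves Theorem A.

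\section{Atypical modular transformation law}

Throughout this section $V$ is of negative type.

\subsection{The continuous part}
The following description of $\cS_c$ is proved in Appendix \ref{appC}.

\begin{theom}\label{heat}
There are $K\ge1$ and $\Pi_i\in\KK[D_u,D_\tau]$ such that every $F\in\cS_c$ has a unique expression
$$F=\sum_if_iH_i,\qquad H_i\text{ holomorphic on }\HH\times\C,\quad\Delta_{m_i}^KH_i=0,$$
and $H_i=q^{-\beta_i}z^{\alpha_i}\Pi_iF$.
\end{theom}

\begin{cor}\label{cont}
Let $F\in\cS_c$.
\begin{enumerate}
\item If $F$ is moderate and $\st$-finite, it is a finite $\C[\tau,u]$-linear combination of typical characters.
\item If $F$ is $\Gamma_N$-finite, it is zero.
\end{enumerate}
\end{cor}

\begin{proof}
(1) By uniqueness, each $H_i$ is $\st$-finite. Expanding in $u$ and using $\Delta_{m_i}^KH_i=0$, we get $H_i=\sum_\lambda P_\lambda(\tau,u)e^{m_i}_\lambda$. Here the $P_\lambda$ are polynomials and $\lambda$ runs over finitely many classes modulo $\Z$.

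A common denominator of the coefficients of $\Pi_i$ has the form $q^n(c(z)+O(q))$ with $c\neq0$. Take a horizontal line in the $u$-plane on which $c$ has no zero. Cauchy's estimates give $H_i=O(e^{C\im\tau})$ on bounded parts of this line. The same bound holds for each Fourier coefficient, so $\re(\lambda^2/4m_i)$ is bounded below on the set where $P_\lambda\ne0$. Since $m_i<0$, this set is finite.

(2) Otherwise $\cS_c$ contains an eigenvector of $\Gamma_N$. By uniqueness, some $H_i\neq0$ is an eigenvector in index $m_i$. For suitable fixed $\tau$ it is a non-zero entire function with $2m_iN^2<0$ zeros in a period parallelogram, which is absurd.
\end{proof}

\subsection{The difference equation}

\begin{prp}\label{difference}
Let $\chi$ be the supercharacter of a simple module $L$. If the charges of $L$ are not rational, then $\chi\in\cT$. If they are rational, there are $N$ and $k\geq1$ such that $\st^N\chi=\chi$ and
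\begin{equation}\label{diff}
(1-\sigma^N)^k\chi=\sum_\nu c_\nu f_{i_\nu}e^{m_{i_\nu}}_{\lambda_\nu},
\end{equation}
a finite sum with $c_\nu\in\C$ and $\lambda_\nu\in\frac1N\Z$.
\end{prp}

\begin{proof}
The characters of $\Gamma_N$ which occur in $\cS/\cS_c$ form a finite subset of $(\C^\times)^2$ which is stable under $SL_2(\Z)$. So they have finite order. After enlarging $N$, the group $\Gamma_N$ acts unipotently on $\cS/\cS_c$.

A linear combination of supercharacters which lies in $\cS_c$ belongs to $\cT$. Indeed Corollary \ref{cont} (1) applies, and we may replace each polynomial coefficient by its constant term, since supercharacters are series in $q$ and $z$ alone.

Now $\st\chi=e^{2\pi ij}\chi$, where $j$ is a charge of $L$. If $j\notin\Q$, then $\chi\in\cS_c$, so $\chi\in\cT$. If $j\in\Q$, we take $Nj\in\Z$. Then $(1-\sigma^N)^k\chi$ lies in $\cS_c$ for large $k$, hence in $\cT$. It is $\st^N$-invariant, so only $\lambda_\nu\in\frac1N\Z$ are needed.
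\end{proof}

With Corollary \ref{triang}, this proves the first two assertions of Theorem B. In the rest of this section we assume \eqref{diff}.

\subsection{Modular transformation of atypical characters}
For $0<\epsilon<\frac1N$ and $m=m_{i_\nu}$ define the Mordell type integral
$$H_\nu=\frac1{\sqrt{2m}}\int_{\epsilon+i\R}\frac{e^{-\pi i\lambda_\nu\xi/m}}{(1-e^{-2\pi iN\xi})^k}\,e^m_\xi\,d\xi .$$
It lies in $\cH_m$, and it is moderate by a direct estimate of the Gaussian integrand.

\begin{theom}\label{Slaw}
There are finitely many simple modules $L'$ and polynomials $P_{L'}$ such that
$$\sS\chi=\sum_{L'}P_{L'}(\tau,u)\sch L'+\sum_\nu c_\nu(\sS f_{i_\nu})H_\nu .$$
\end{theom}

\begin{proof}
Put $G=\sS\chi-\sum_\nu c_\nu(\sS f_{i_\nu})H_\nu$. It is moderate, and it lies in $\cS$ by Proposition \ref{jacobi} and Lemma \ref{Wm}. By \eqref{gauss} we have $(1-\st^{-N})^kH_\nu=\sS e^m_{\lambda_\nu}$. Applying $\sS$ to \eqref{diff} therefore gives $(1-\st^{-N})^kG=0$.

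As $\cS/\cS_c$ is finite-dimensional, $p(\sT)G\in\cS_c$ for some non-zero polynomial $p$. This function is moderate and $\st$-finite, so it is $\sT$-finite by Corollary \ref{cont} (1). Hence $G$ is $\sT$-finite.

By Lemma \ref{expand}, $G$ is a finite sum of regular series with exponents in distinct classes, and each of them is killed by $I$. Theorem \ref{complete} writes $G$ as $\sum P_{L'}\sch L'$. The sum is finite by Corollary \ref{triang}.
\end{proof}

Expanding $\sS f_{i_\nu}$ by Theorem \ref{typical}, we obtain Theorem B (1).

\subsection{Expression in terms of Appell--Lerch sums}
Zwegers' normalized Appell--Lerch sum is
$$\mu(u,v;\tau)=\frac{e^{\pi iu}}{\vartheta(v;\tau)}\sum_{n\in\Z}\frac{(-1)^nq^{n(n+1)/2}e^{2\pi inv}}{1-zq^n},
\quad\vartheta(v;\tau)=\sum_{n\in\frac12+\Z}q^{n^2/2}e^{2\pi in(v+\frac12)}.$$
Put $A=\mu(u,\frac12;\tau)$, in weight $\frac12$ and index $-\frac12$. We use three facts from \cite{Zw}.
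\begin{enumerate}
\item We have $\st A=-A$ and $(1-\sigma)A=e^{-1/2}_{-1/2}$ (Proposition 1.4).
\item The Jacobi orbit of $A$ spans a finite-dimensional space modulo $\cH_{-1/2}$. Indeed, by Propositions 1.4 and 1.5, the half-period translates of the functions $\mu(u+v,v;\tau)$, with $v$ a non-zero half-period, are permuted up to scalars, Gaussians and translates of the Mordell integral. The last two lie in $\cH_{-1/2}$.
\item Adding Zwegers' real-analytic term $\frac i2R(u-\frac12;\tau)$ to $A$ gives a function $\widehat A$ which is finite under the Jacobi group (Theorem 1.11).
\end{enumerate}

For $m=m_{i_\nu}$ and $\lambda=\lambda_\nu$, put $a=2|m|N\in\Z$, $r=-\frac12-\frac\lambda a$, and
$$A_\nu(\tau,u)=(\sigma^rA)(aN\tau,au),\qquad B_\nu=\binom{\frac{D_u-\lambda}{2mN}+k-1}{k-1}A_\nu .$$
These functions have index $-a^2/2aN=m$. Define $\widehat B_\nu$ in the same way from $\widehat A$.

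\begin{theom}\label{mock}
The function $\phi=\chi-\sum_\nu c_\nu f_{i_\nu}B_\nu$ is a meromorphic Jacobi form. The function $\widehat\chi=\chi+\sum_\nu c_\nu f_{i_\nu}(\widehat B_\nu-B_\nu)$ is a real-analytic Jacobi form.
\end{theom}

\begin{proof}
By (1) we have $\st^NA_\nu=A_\nu$ and $(1-\sigma^N)A_\nu=e^m_\lambda$. The operator $n=(D_u-\lambda)/2mN$ satisfies $\sigma^Nn=(n-1)\sigma^N$ and $ne^m_\lambda=0$. So for $l\ge1$ Pascal's rule gives
$$(1-\sigma^N)\binom{n+l}{l}A_\nu=\binom{n+l-1}{l-1}A_\nu .$$
Thus $(1-\sigma^N)^kB_\nu=e^m_\lambda$. By \eqref{diff}, $\phi$ is $\Gamma_N$-finite. As $\Gamma_N$ is normal, so is every element of the span $O$ of its Jacobi orbit. Hence $O\cap\cS_c=0$ by Corollary \ref{cont} (2).

Rational translations and rescalings preserve solutions of heat equations, and they conjugate the Jacobi group into a commensurable group. The Jacobi group conjugates polynomials in $D_u$ into polynomials of the same degree in $D_u$ and $\tau D_u+2mu$, and both operators commute with $\Delta_m$. So (2) shows that the orbit of $B_\nu$ spans a finite-dimensional space modulo $\cH_m$.

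By Lemma \ref{Wm} and Proposition \ref{jacobi}, $O$ is therefore finite-dimensional modulo $\cS_c$. Hence $O$ is finite-dimensional. In the same way (3) shows that $\widehat B_\nu$ is finite under the Jacobi group, and $\widehat\chi=\phi+\sum c_\nu f_{i_\nu}\widehat B_\nu$.
\end{proof}

This completes the proof of Theorem B.

\section{Examples}

\begin{ex}
Let $V$ be the simple $\mathcal N=2$ VOSA of central charge $3(1-2a)$, where $a=p'/p$ in lowest terms and $p\geq2$. By \cite[Theorem 1.3]{KS}, its Neveu--Schwarz Zhu algebra is $\C[\omega,J]/(g_1,g_2)$, where $g_1,g_2$ are the classes of null vectors of weights $(p-1)p'$ and $(p-1)p'+1$. Give $\omega$ and $J$ the degrees $2$ and $1$. The homogeneous parts of $g_1,g_2$ in these two weights vanish in $R_V$ modulo the odd generators.

By \cite{Ad} (see \cite[\S2.4]{Sa}), the zero set of $(g_1,g_2)$ consists of $(p-1)(p'-1)/2$ parabolas $\omega+J^2/4a=\text{const}$ and $p(p-1)/2$ isolated points. Dividing by the equations of the parabolas leaves polynomials of degrees at most $p-1$ and $p$, with $p(p-1)/2$ isolated common zeros. This is the maximum allowed by the weighted B\'ezout theorem, so their parts of degrees $p-1$ and $p$ have only the origin as a common zero.

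Hence $\omega+J^2/4a$ is nilpotent in $R_V$. So $V$ is relatively cofinite, and all $m_i$ equal $-a$. Theorem B (1) has the shape of the law in \cite[\S4.4]{Sa}. The other three kinds of characters considered there are obtained by shifting $u$ by half-periods.
\end{ex}

\begin{ex}
Let $\mathfrak g$ be $\mathfrak{sl}_{n|1}$ with $n\ge2$, or $\mathfrak{osp}_{2|2n}$. Let $V$ be a quotient of the affine VOSA of $\mathfrak g$ on which the simple component of $\mathfrak g_{\bar0}$ acts integrably at positive level. Let $J$ span the centre of $\mathfrak g_{\bar0}$, with charges $\pm1$ on $\mathfrak g_{\bar1}$. The simple component and the odd part are nilpotent in $R_V$, so $V$ is relatively cofinite. Since $\kappa<0$, it is of negative type. Theorem B thus applies to all its simple modules.
\end{ex}

\begin{ex}
In both examples $\omega+cJ^2$ is nilpotent in $R_V$ for some $c>0$. This property and \eqref{cof} pass to the tensor product with any $C_2$-cofinite VOSA of CFT type. They also pass to any conformal extension $V'$ of CFT type, with integral charges, such that $R_{V'}$ is finite over $R_V$. So Theorem B holds for all these algebras, whether or not their characters are known.
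\end{ex}

\appendix

\section{Proof of the classification}\label{appA}

We prove Theorem \ref{families}. Let $\mathcal A$ be the Ramond twisted Zhu algebra. Its simple graded modules correspond to the simple positive energy Ramond modules, and $\gr\mathcal A$ is a quotient of $R_V$; see \cite[\S2]{DSK}. So $\mathcal A=\bigoplus_d\mathcal A^d$ is finite over $\C[J]$ and has finitely many charges.

Taking the space of maximal charge identifies the simple modules with the simple graded modules over
$$\mathcal B=\mathcal A^0\Big/\sum_{d>0}\mathcal A^{-d}\mathcal A^d .$$
This algebra is finite over the central subalgebra $\C[J]$. All of this remains true over the algebraic closure $F$ of $\C(\lambda)$. Hence there are finitely many simple modules $\mathbf L_i$ over $F$ with highest charge $\lambda$. Let $(h_i,\lambda)\in F^2$ be the highest weight of $\mathbf L_i$. By Lemma \ref{growth}, its supercharacter is $q^{h_i}z^\lambda f_i^\circ$ with $f_i^\circ\in\Z[z^{\pm1}][[q]]$ convergent.

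\subsection{Spectral flow of a family}
By Lemma \ref{growth}, $\sigma^n\mathbf L_i$ is a simple module, and its highest charge lies in $\lambda+\Q$. So it is the base change of some $\mathbf L_{i'}$ along an automorphism of $F$ which translates $\lambda$ by a rational number. Two values of $n$ give the same $i'$. Therefore $\sigma^N\mathbf L_i$ is the base change of $\mathbf L_i$ along an automorphism $\theta$ with $\theta(\lambda)=\lambda+\delta$, for some $N>0$ and $\delta\in\Q$.

The highest weight of $\sigma^N\mathbf L_i$ is the spectral flow of a weight in $(h_i,\lambda)+\Z^2$. Hence
$$\theta(h_i)-h_i\in N\lambda+\Q .$$
If $\delta$ were zero, $h_i$ would have infinitely many conjugates over $\C(\lambda)$. So $m_i=\delta/2N$ is non-zero. For a suitable $\alpha_i\in\Q$, the element $\beta_i=h_i-(\lambda+\alpha_i)^2/4m_i$ is fixed by $\theta$. The coefficients of its minimal polynomial are periodic rational functions, so $\beta_i\in\C$.

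The supercharacter of $\mathbf L_i$ is thus $f_ie^{m_i}_{\lambda+\alpha_i}$, and the isomorphism above says that $\sigma^Nf_i=f_i$. The same holds for the ordinary character, which is not zero. A non-zero entire theta function has non-negative index, so $m_i\le\frac\kappa2$. This proves (3).

\subsection{Specialization}
Choose a finite extension of $\C(\lambda)$ over which the $\mathbf L_i$ are defined, and let $\mathcal O$ be the integral closure of $\C[\lambda]$ in it. Consider the $\mathcal O$-form of $\mathbf L_i$ generated by a homogeneous vector of highest weight. Its weight spaces are finitely generated by Lemma \ref{growth} (1), hence projective. Its fibres at the closed points of $\operatorname{Spec}\mathcal O$ are, by definition, the standard modules. After renaming $\lambda+\alpha_i$ as $\lambda$, this gives (1).

The highest weight spaces of the $\mathbf L_i$ are the composition factors of $F\otimes_{\C[J]}\mathcal B$. A composition series spreads out over a non-empty open subset of $\operatorname{Spec}\mathcal O$. Its factors stay simple on a smaller such subset, by Burnside's theorem for $\mathcal B\rtimes\Z/2$. So, apart from finitely many $j$, their fibres exhaust the simple modules of $\mathcal B/(J-j)$. Each remaining $j$ contributes finitely many simple modules.

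Since $\mathbf L_i$ is simple, finitely many products of modes embed a given weight space into a power of the highest weight space. This persists in all but finitely many fibres. So all but countably many standard modules are simple, which proves (2).

For (4), let $v$ be a vector of highest weight in $\mathbf L_i$. Then $\gr(\mathcal Av)$ is a cyclic $R_V$-module killed by $\omega-J^2/4m_i$. It has infinite dimension over $\C$, because $\lambda$ is transcendental. If $m_i$ were different from all $n_l$, then $J$ would act nilpotently on it, contradicting \eqref{cof}. \qed

\section{Jacobi invariance and completeness of characters}\label{appB}

\subsection{Proof of Proposition \ref{jacobi}}
The relations \eqref{B1} and \eqref{B2} are invariant under $\st$ and $\sT$. Since $\sigma$ is conjugate to $\st^{-1}$, it remains to treat $\sS$.

Over $\MM$, relation \eqref{B1} and the first equation of \eqref{B2} say the following. The series $Z(Y(a,x)b)$ is the expansion of a function $F_{a,b}(x)$, with values in the target module and with poles only on $2\pi i(\Z+\Z\tau)$, such that
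$$F_{a,b}(x+2\pi i)=F_{a,b}(x),\qquad F_{a,b}(x+2\pi i\tau)=z^{-d}F_{a,b}(x).$$
For $d=0$, the element $C(a,b)$ is the mean $\langle F_{a,b}\rangle$ over the period $2\pi i$.

Let $Z$ be the universal block over $\DD$, and let a prime denote pull-back under $(\tau,u)\mapsto(-1/\tau,u/\tau)$. Put
$$g=e^{-uJ_{(1)}}\tau^{-L_0}\in\operatorname{End}V,\qquad\rho=e^{-\pi i\kappa u^2/\tau},\qquad\widetilde Z(b)=\rho\,Z'(gb).$$
We claim that $\widetilde Z$ is a block. We have $gY(a,x)=e^{-udx/\tau}Y(ga,x/\tau)g$. Hence
$$\widetilde F_{a,b}(x)=\rho\,e^{-udx/\tau}F'_{ga,gb}(x/\tau),$$
and this has the required periods.

From $E_0(x-2\pi i\tau)=E_0(x)+1$ we get, for $d=0$,
$$\langle F'(x/\tau)\rangle=\langle F\rangle'-\frac\tau{2\pi i}\Res_{y=0}yF'(y).$$
Also $gJ=\tau^{-1}(J-\kappa u\vac)$ and $g\omega=\tau^{-2}(\omega-uJ+\frac12\kappa u^2\vac)$. Therefore
\begin{align*}
\rho^{-1}\langle\widetilde F_{J,b}\rangle&=\frac{\bigl((D_uZ)'-\kappa uZ'\bigr)(gb)}{\tau}-\frac{Z'(J_{(1)}gb)}{2\pi i},\\
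\rho^{-1}\langle\widetilde F_{\omega,b}\rangle&=\frac{\bigl((D_\tau Z)'-u(D_uZ)'+\frac12\kappa u^2Z'\bigr)(gb)}{\tau^2}-\frac{Z'((L_0-uJ_{(1)})gb)}{2\pi i\tau}.
\end{align*}
We have $e^{-uJ_{(1)}}L_0=(L_0-uJ_{(1)})e^{-uJ_{(1)}}$. So, by the chain rule, the right-hand sides are $\rho^{-1}D_u\widetilde Z(b)$ and $\rho^{-1}D_\tau\widetilde Z(b)$. This proves the claim.

Thus $\II$ kills $\widetilde Z(\vac)=\rho Z'(\vac)$, that is, $\sS^{-1}\II\sS\subset\II$. Equality holds because $\sS^4=1$. The ideal $\II_c$ is then invariant by its intrinsic description, and so are $\cS$ and $\cS_c$. Finally $\cS/\cS_c$ embeds in $\operatorname{Hom}_{\DD}(\II_c/\II,\MM)$, whose dimension over $\C$ is at most $\dim_\MM\II_c/\II$. \qed

\subsection{Formal solutions}

\begin{lem}\label{formal}
Let $X$ be a finite $\cD$-module.
\begin{enumerate}
\item Every homomorphism from a submodule of $X$ to $\FF_{h,j}$ extends to $X$.
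\item Suppose that $v\in X$ is not $\Lambda[D_u]$-torsion. For all but finitely many $j$, there are $h$ and a homomorphism $X\to\FF_{h,j}$ which is non-zero on $v$.
\end{enumerate}
\end{lem}

\begin{proof}
The space $E=\C[\tau,u]q^hz^j$ is an injective $\C[D_u,D_\tau]$-module, namely the injective hull of a residue field. Taking the $q^hz^j$-term identifies the homomorphisms $X\to\FF_{h,j}$ with the $\C[D_u,D_\tau]$-linear maps $\psi\colon X\to E$ which kill $q^nX_+$ for some $n$. The inverse sends $\psi$ to $v\mapsto\sum_{n,d}q^nz^d\psi(q^{-n}z^{-d}v)$.

(1) For a submodule $X'$ take $X'_+=X'\cap X_+$. A map $\psi$ on $X'$ which kills $q^nX'_+=X'\cap q^nX_+$ extends by zero to $X'+q^nX_+$. It then extends to $X$ because $E$ is injective.

(2) By (1) we may assume $X=\cD v$. As $X_+$ is finitely generated and not torsion, there is a non-zero $\Lambda_+[D_u]$-linear map $X_+\to\Lambda_+[D_u]$. After dividing by a power of $q$, it induces a non-zero map $X_+/qX_+\to\C[z^{\pm1}][D_u]$.

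So some element of $X_+/qX_+$ has an annihilator in $\C[D_u,D_\tau]$ which meets $\C[D_u]$ trivially. For all but finitely many $j$, this annihilator has a zero $(D_u,D_\tau)=(j,h)$. Send the element to $q^hz^j\in E$ and extend to $X/qX_+$. The resulting homomorphism is non-zero, so it is non-zero on $v$.
\end{proof}

\subsection{Proof of Theorem \ref{complete}}
By Lemma \ref{formal} (1), the given series is $Z(\vac)$ for a block $Z$ with values in $\FF_{h,j}$. The relations respect parity, so we may assume that $Z$ vanishes on odd vectors. By Lemma \ref{Mfinite}, all exponents of $q$ in $Z(V)$ lie in a set $h_0+\Z_{\ge0}$. For $p=(h',j')\in(h,j)+\Z^2$ let $Z_p(b)\in\C[\tau,u]$ be the coefficient of $q^{h'}z^{j'}$. On such coefficients $D_\tau$ and $D_u$ act as $h'+\partial_\tau/2\pi i$ and $j'+\partial_u/2\pi i$.

\emph{Step 1: correlation functions.}
By \eqref{B1}, $Z_p(Y(a,x)b)$ is the expansion of a rational function of $w$. Its poles lie in $\{0,1,\infty\}$, and those at $0$ and $\infty$ have order at most $h'-h_0$. Let $Z^\infty_p(a_k;b)$ and $Z^0_p(a_k;b)$ be the coefficients of $w^{-k}$ in its expansions at $\infty$ and at $0$. Their difference is $\sum_nk^nZ_p(a_{(n)}b)/n!$. So \eqref{B1} and \eqref{B2} give
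\begin{equation}\label{two}
\begin{gathered}
Z^0_p(a_k;b)=Z^\infty_{p+(-k,d)}(a_k;b),\\
Z_p^\infty(J_0;b)=D_uZ_p(b),\qquad Z_p^\infty(\omega_0;b)=D_\tau Z_p(b).
\end{gathered}
\end{equation}

Multiply $Z_p(Y(a^1,x_1)\cdots Y(a^r,x_r)\vac)$ by a large even power of $\prod_{i<l}(w_i-w_l)$. By locality, the result is a power series in the $x_i$, in which any of the vertex operators may be moved to the left. In each variable it therefore lies in a fixed finite-dimensional space of Laurent polynomials in $w_i$. Hence it is a Laurent polynomial in all the $w_i$.

We obtain rational functions $\Phi_p(a^1,w_1;\dots;a^r,w_r)$ with poles only at $w_i=0,\infty,w_l$. They are supersymmetric, and they inherit the operator product expansion from $V$.

Let $\mathcal U$ be the free algebra on the modes $a_k$, taken linear in $a$. Define $\varphi_p(a^1_{k_1}\cdots a^r_{k_r})$ as the coefficient of $\prod w_i^{-k_i}$ in the expansion of $\Phi_p$ in the region $|w_1|>\dots>|w_r|$. Apply \eqref{two} to $b=Y(a^2,x_2)\cdots Y(a^r,x_r)\vac$, and iterate. For words $X,Y$, where $Y$ shifts weights by $\delta$, we get
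\begin{equation}\label{kms}
\begin{gathered}
\varphi_p(XY)=(-1)^{|X||Y|}\varphi_{p+\delta}(YX),\\
\varphi_p(XJ_0)=D_u\varphi_p(X),\qquad\varphi_p(X\omega_0)=D_\tau\varphi_p(X).
\end{gathered}
\end{equation}

\emph{Step 2: modules.}
Let $M_p=\mathcal U/\{Y:\varphi_p(\mathcal UY)=0\}$, with generator $v_p$. By \eqref{kms}, a word which lowers the conformal weight by more than $h'-h_0$ kills $v_p$.

For words $X,Y$, the series $\varphi_p(Xa(x_1)b(x_2)Y)$ and $\pm\varphi_p(Xb(x_2)a(x_1)Y)$ are expansions of one rational function. Its pole along $w_1=w_2$ has order bounded in terms of $a$ and $b$, and its expansion there is $\varphi_p(X(Y(a,x)b)(x_2)Y)$. So $M_p$ is a weak module.

By \eqref{kms}, $\varphi_p$ kills commutators with $\omega_0$ and $J_0$. So it vanishes on words which shift the weight, and $M_p$ is graded. By Lemma \ref{growth} (1), $\varphi_p(\mathcal U)$ is a finitely generated $\C[D_u]$-submodule of $\C[\tau,u]$, so it consists of polynomials of bounded degree. By \eqref{kms} again, $v_p$ is a generalized eigenvector of weight $p$. Hence $M_p$ is a module, and its weight spaces are finite-dimensional by Lemma \ref{growth} (1).

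\emph{Step 3: idempotents.}
Consider the linear category whose objects are the pairs $(p,\varepsilon)$ with $\varepsilon\in\Z/2$. The morphisms $(p,\varepsilon)\to(p',\varepsilon')$ are the vectors of $M_p$ of weight $p'$ and parity $\varepsilon'-\varepsilon$. By \eqref{kms}, multiplication of words gives a well-defined composition, and the functionals $(-1)^\varepsilon\varphi_p$ form a trace on this category.

The morphism spaces are finite-dimensional. The simple modules over the category are simple quotients of the $M_p$ or of their parity reversals. So they are simple $V$-modules $L$, with weights in $(h_0+\Z_{\ge0})\times(j+\Z)$.

Decompose the identity of $(p,\varepsilon)$ into primitive orthogonal idempotents. The number of those which belong to $L$ is the dimension of the subspace $L_{p,\varepsilon}$ of weight $p$ and parity $\varepsilon$. Idempotents belonging to the same $L$ are equivalent, so they have the same trace $2P_L\in\C[\tau,u]$, independent of $(p,\varepsilon)$. Thus
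$$(-1)^\varepsilon Z_p(\vac)=2\sum_LP_L\dim L_{p,\varepsilon}.$$
Subtracting the two equations gives $Z_p(\vac)=\sum_LP_L\sdim L_p$ for all $p$. \qed

\section{Proof of the reduction to heat equations}\label{appC}

We prove Theorem \ref{heat}. Put $\Delta_i=D_\tau-\beta_i-(D_u+\alpha_i)^2/4m_i$, the conjugate of $\Delta_{m_i}$ by $q^{\beta_i}z^{-\alpha_i}$. Consider the map
$$\pi_K\colon\cD\to\bigoplus_i\cD/\cD\Delta_i^K,\qquad P\mapsto(P\circ f_i^\circ)_i,$$
whose target is a finite module. Its kernel $I_K$ decreases with $K$, and it kills $\sum f_iH_i$ whenever $\Delta_{m_i}^KH_i=0$ for all $i$.

\begin{lem}\label{C1}
For large $K$, the image of $I_K$ in $\cD/I$ is $\Lambda[D_u]$-torsion.
\end{lem}

\begin{proof}
The ranks of these images are constant for $K\ge K_0$. Suppose that the image of some $P\in I_{K_0}$ is not torsion. For each $K\geq K_0$ choose $0\neq Q_K\in\Lambda[D_u]$ with $Q_KP\in I_K+I$.

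If $Q_K$ kills a non-zero regular series in $\FF_{h,j}$, then $j$ lies in one of finitely many classes modulo $\Z$. Indeed, comparing the terms of lowest order in $q$ and then highest order in $z$ gives an indicial equation. So we can choose a generic $j$ which avoids these classes for all $K$, and for which Lemma \ref{formal} (2) applies. We obtain $G\in\FF_{h,j}$ with $IG=0$ and $PG\ne0$.

By Theorem \ref{complete} and Remark \ref{generic} (2), $G=\sum_{m_i=m}P_i(\tau,u)f_ie^m_\lambda$ for a single pair $(m,\lambda)$. A power of $\Delta_m$ kills each $P_ie^m_\lambda$, so $I_KG=0$ for large $K$. Then $Q_K$ kills the non-zero regular series $PG$, which contradicts the choice of $j$.
\end{proof}

\begin{lem}\label{C2}
If $V$ is of negative type, then $\pi_K$ is surjective over $\KK$.
\end{lem}

\begin{proof}
A homomorphism from the cokernel to $\FF_{h,j}$ is a tuple of series $G_i$ with $\Delta_i^KG_i=0$ and $\sum f_i^\circ G_i=0$. The first equation confines the exponents of $G_i$ to highest weights of standard modules of the $i$-th family. For generic $j$, the second then reads $\sum_{m_i=m}P_i(\tau,u)f_ie^m_\lambda=0$ for a single pair $(m,\lambda)$. So all $G_i$ vanish. By Lemma \ref{formal} (2), the cokernel is torsion. Hence its version over $\MM$ has finite dimension.

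Suppose that it is not zero. Then on a small polydisc $U\times U'\subset\HH\times\C$ there is a non-zero holomorphic solution of
\begin{equation}\label{relation}
\Delta_{m_i}^KH_i=0,\qquad\sum_if_iH_i=0 .
\end{equation}
Each $H_i$ is a sum of terms $\tau^lH$ with $l<K$ and $\Delta_{m_i}H=0$. Since $D_u^{2n}H=(4m_iD_\tau)^nH$, Cauchy's estimates in $\tau$ show that the Taylor series of $H$ in $u$ is entire. So the solution extends to $U\times\C$.

The solutions of \eqref{relation} on $U\times\C$ thus form a non-zero finite-dimensional space. It is stable under $\Gamma_N$, acting on $H_i$ in index $m_i$, because the $f_i$ are $\Gamma_N$-invariant. A common eigenvector gives a non-zero entire theta function of negative index, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{heat}]
Take $K$ as in Lemma \ref{C1}. Then the version of $I_K$ over $\MM$ is contained in $\II_c$, so it kills every $F\in\cS_c$.

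By Lemma \ref{C2} we can choose $\Pi_i\in\KK[D_u,D_\tau]$ which $\pi_K$ maps to the generator of the $i$-th summand. The operators $1-\sum f_i^\circ\Pi_i$ and $\Delta_i^K\Pi_i$ lie in the kernel of $\pi_K$. So the meromorphic functions $H_i=q^{-\beta_i}z^{\alpha_i}\Pi_iF$ satisfy $F=\sum f_iH_i$ and $\Delta_{m_i}^KH_i=0$. Applying $\Pi_i$ to any such expression for $F$ proves uniqueness.

Finally, $H_i$ has no poles. Along a polar divisor of the form $\tau=\text{const}$, the term $D_\tau^KH_i$ in $\Delta^K_{m_i}H_i$ would have a pole of strictly higher order than all other terms. Along any other polar divisor, the same would be true of $D_u^{2K}H_i$.
\end{proof}

\end{document}
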